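\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\renewcommand{\a}{\mathbf a}
\renewcommand{\b}{\mathbf b}
\renewcommand{\k}{\mathbf k}
\newcommand{\s}{\mathbf s}
\newcommand{\f}{\mathbf f}
\newcommand{\g}{\mathbf g}
\newcommand{\ahom}{\bar{\mathbf a}}
\newcommand{\shom}{\bar{\mathbf s}}
\newcommand{\khom}{\bar{\mathbf k}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cu}{\square}
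\newcommand{\A}{\mathcal A}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\indc}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}

\title{Stochastic homogenization and quenched invariance principles\\ under minimal ellipticity assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a divergence-form elliptic equation with stationary, ergodic coefficients homogenizes almost surely if and only if large-scale averages of the gradient and flux of each solution are controlled by its energy. The coefficients may be degenerate, unbounded and nonsymmetric, and need not have any moments. In particular, each of the two ellipticity hypotheses in a theorem of Lau, finite first moments and coarse-grained ellipticity, gives homogenization without the other. Under the first moment condition alone we also prove the quenched invariance principle in every dimension, both for diffusions with smooth coefficients and for the random conductance model.
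\end{abstract}

\section{Introduction}

\subsection{Statement of results}
This paper concerns the limit $\ep\to0$ in the equation
\begin{equation}\label{e.pde}
-\nabla\cdot\a^\ep\nabla u^\ep=\nabla\cdot\f\quad\text{in }U\subset\R^d,\qquad \a^\ep:=\a(\cdot/\ep),
\end{equation}
where $d\ge2$ and $\a$ is a random matrix field which is stationary (P1) and ergodic (P2). We write $\s$ and $\k$ for its symmetric and skew-symmetric parts, and $\b:=\s+\k^t\s^{-1}\k$. The assumptions are collected in Section~\ref{ss.assumptions}.

Lau~\cite[Theorem 1.1]{Lau} proved that~\eqref{e.pde} homogenizes when two further conditions both hold. The first, (P3), is that $\s^{-1}$ and $\b$ have finite expectation. The second is a coarse-grained ellipticity condition in the sense of Armstrong and Kuusi~\cite{AK}, with exponents $s+t<1$, which controls averages of solutions over all triadic subcubes of a large cube. We replace both by one condition, which involves only macroscopic averages and is also necessary.

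Set $\cu_n:=(-\frac123^n,\frac123^n)^d$. We call a field $\a$ \emph{elliptic on average} if, for all $\psi\in C_c^\infty(\cu_0)$ and $\f\in C_c^\infty(\cu_0;\R^d)$, there is $C(\a,\psi,\f)<\infty$ such that
\begin{equation}\label{e.average}
\biggl|\int\psi\nabla u^\ep\biggr|+\biggl|\int\psi\,\a^\ep\nabla u^\ep\biggr|
\le C\biggl(1+\int_{\cu_0}\nabla u^\ep\cdot\s^\ep\nabla u^\ep\biggr)^{1/2}
\end{equation}
for every $\ep\in\{1,3^{-1},3^{-2},\dots\}$ and every solution $u^\ep\in H^1_{\s^\ep}(\cu_0)$ of~\eqref{e.pde} in $\cu_0$. For a fixed $\ep$ such a bound always holds, so only the limit $\ep\to0$ matters.

\begin{theorem}\label{t.main}
Assume \textup{(P1)} and \textup{(P2)}. The following are equivalent.
\begin{enumerate}
\item[\textup{(i)}] With positive probability, $\a$ is elliptic on average.
\item[\textup{(ii)}] There is a deterministic matrix $\ahom$, with positive definite symmetric part, such that almost surely the following hold for every bounded Lipschitz domain $U$ and $\f\in C^\infty(\overline U;\R^d)$.
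\begin{enumerate}
\item[\textup{(a)}] Every sequence of solutions $u^\ep\in H^1_{\s^\ep}(U)$ of~\eqref{e.pde}, with $\ep\to0$ and $\int_U\nabla u^\ep\cdot\s^\ep\nabla u^\ep$ bounded, has a subsequence along which, for some $u\in H^1(U)$,
\begin{equation}\label{e.conv}
(\nabla u^\ep,\a^\ep\nabla u^\ep)\to(\nabla u,\ahom\nabla u)\quad\text{in }\mathcal D'(U).
\end{equation}
\item[\textup{(b)}] Let $g$ be Lipschitz, and let $u^\ep$ and $u$ solve~\eqref{e.pde} and $-\nabla\cdot\ahom\nabla u=\nabla\cdot\f$, respectively, with boundary values $g$. Then $u^\ep\to u$ in $L^1(U)$ and~\eqref{e.conv} holds as $\ep\to0$.
\end{enumerate}
\end{enumerate}
\end{theorem}

Either hypothesis of~\cite{Lau} implies (i), and the choice between them only determines the topology in~\eqref{e.conv}. We write $\ahom=\shom+\khom$ as above, and $\langle F\rangle:=\E\int_{\cu_0}F$.

\begin{corollary}\label{c.moments}
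Assume \textup{(P1)}, \textup{(P2)} and \textup{(P3)}. Then \textup{(ii)} holds and
\begin{equation}\label{e.bounds}
\langle\s^{-1}\rangle^{-1}\le\shom\le\shom+\khom^t\shom^{-1}\khom\le\langle\b\rangle .
\end{equation}
In \textup{(b)} one may take any $\f\in L^\infty(U;\R^d)$, and~\eqref{e.conv} holds weakly in $L^1(U)$.
\end{corollary}

\begin{corollary}\label{c.coarse}
Assume \textup{(P1)}, \textup{(P2)} and the coarse-grained ellipticity condition \textup{(P4$'$)} with exponent $\gamma<1$. Then \textup{(ii)} holds. Almost surely, for all $\alpha\in(\gamma,1)$, $\f\in H^\alpha(\cu_0;\R^d)$ and $g\in H^{1+\alpha}(\cu_0)$, the solutions of the Dirichlet problems in $\cu_0$ satisfy
\[
\|\nabla u^\ep-\nabla u\|_{H^{-\alpha}(\cu_0)}+\|\a^\ep\nabla u^\ep-\ahom\nabla u\|_{H^{-\alpha}(\cu_0)}\to0 .
\]
\end{corollary}

Corollary~\ref{c.coarse} gives the convergence in~\cite[Theorem 1.1]{Lau} without (P3), and with $s+t<1$ relaxed to $\max\{s,t\}<1$. Corollary~\ref{c.moments} replaces the condition $\b\in L^p$, $\s^{-1}\in L^q$, $\frac1p+\frac1q<\frac2d$ of~\cite[Corollary 1.3]{Lau} by $p=q=1$. Neither exponent can be lowered, since the effective conductivities of a scalar laminate are its arithmetic and harmonic means. Some change of topology is unavoidable, by Example~\ref{ex.fibres}.

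The first moment condition also suffices for the quenched invariance principle. To have a classically defined process we assume that the coefficients are smooth, but we require no bound of any kind on their derivatives.

\begin{theorem}\label{t.qip}
Assume \textup{(P1)}, \textup{(P2)} and \textup{(P3)}, and that almost surely $\a$ is smooth and $\s$ is everywhere positive definite. Then, for almost every $\a$ and every starting point, the diffusion $X$ with generator $\nabla\cdot\a\nabla$ does not explode, and $(\ep X_{t/\ep^2})_{t\ge0}$ converges in law in $C([0,\infty);\R^d)$ to a Brownian motion with covariance $2\shom$.
\end{theorem}

\begin{theorem}\label{t.rcm}
Let $\omega(e)\in(0,\infty)$ be stationary, ergodic conductances on the nearest-neighbour edges of $\Z^d$, with $\E[\omega(e)]<\infty$ and $\E[\omega(e)^{-1}]<\infty$ for each edge $e$. Let $X$ start at $0$ and jump across each edge $e$ at rate $\omega(e)$. Then, for almost every $\omega$, the process $(n^{-1}X_{n^2t})_{t\ge0}$ converges in law in the Skorokhod topology to a Brownian motion with a deterministic, nondegenerate covariance.
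\end{theorem}

Several cases of Corollary~\ref{c.moments} are known. For symmetric coefficients, first moments are the usual hypothesis in the variational theory; see~\cite{JKO,RR}. For uniformly elliptic $\s$ and square-integrable $\k$, see Oelschl\"ager~\cite{Oel} and Fehrman~\cite{Feh}. The closest result allowing both degeneracies is due to T\'oth~\cite{Toth26}. Under the lattice analogue of (P3), he proved a central limit theorem in probability with respect to the environment, extending the reversible case~\cite{DFGW}. We are not aware of an earlier necessary and sufficient condition like that of Theorem~\ref{t.main}.

Theorem~\ref{t.rcm} is due to Biskup~\cite{Bis} for $d=2$. For $d\ge3$ the first moment condition has been expected to be the optimal one; see~\cite[Section 3.1]{And}. Andres, Deuschel and Slowik~\cite{ADS} required $\frac1p+\frac1q<\frac2d$, and the best result known to us, by Bella and Sch\"affner~\cite{BS}, requires $\frac1p+\frac1q<\frac2{d-1}$. Moments of order less than one do not suffice in general~\cite{BBT}. In the continuum, quenched invariance principles were proved for symmetric fields with $\frac1p+\frac1q<\frac2d$ in~\cite{CD}, for periodic potentials under first moments in~\cite{BM}, and for stream matrices with more than $d$ moments in~\cite{FK}. T\'oth~\cite{Toth18} proved a quenched central limit theorem for elliptic lattice walks whose stream tensor has $2+\delta$ moments.

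The proofs in~\cite{ADS,BS,CD} show that the corrector is uniformly sublinear. This can fail when $\frac1p+\frac1q>\frac2{d-1}$~\cite{BCKW}, as can local boundedness of solutions; see~\cite{AAKT} for the sharp range. We instead write the corrector as a Lipschitz function plus a \emph{stationary} function of finite energy, using Lipschitz truncation~\cite{AF}. We then cut the stationary part at dyadic levels, as in Maz'ya's capacitary inequality~\cite{Maz}. The energies of the pieces are summable, and this gives almost sure convergence.

Theorem~\ref{t.main} rests on a related observation: an estimate which holds at a positive density of points holds everywhere above a stationary, sublinear radius. Lipschitz radii of this kind are familiar from~\cite{GNO}. Averaging at this radius produces integrable random fields even when $\a$ has no moments. We do not prove an invariance principle under (i) alone, nor for nonsmooth coefficients in the continuum.

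Section~\ref{s.det} contains the deterministic preliminaries, and Section~\ref{s.conv} constructs $\ahom$. Theorem~\ref{t.main} and its corollaries are proved in Section~\ref{s.dir}, and the invariance principles in Section~\ref{s.qip}. The proof of Theorem~\ref{t.rcm} is independent of Sections~\ref{s.det}--\ref{s.dir}.

\subsection{Statement of assumptions and examples}\label{ss.assumptions}
We use the class of fields in~\cite{Lau}. Thus $\Omega$ consists of the fields $\a$ for which $\s$ is positive definite almost everywhere, $\s,\s^{-1}\in L^1_\loc$, and
\begin{equation}\label{e.skew}
\s^{-1/2}\k\s^{-1/2}\in L^\infty_\loc\qquad\text{or}\qquad \s^{-1/2}\k,\ \s^{-1/2}\nabla\cdot\k\in L^2_\loc .
\end{equation}
It carries the $\sigma$-field generated by integrals of $\a$ against test functions, and the shifts $T_z\a=\a(\cdot+z)$. We abbreviate
\[
Lu:=\nabla\cdot\a\nabla u,\qquad W(u):=(\nabla u,\a\nabla u),\qquad |\xi|_\s^2:=\xi\cdot\s\xi,\qquad\|\xi\|_{\s,U}^2:=\int_U|\xi|_\s^2 .
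\]
Since $\b=\a^t\s^{-1}\a=\a\s^{-1}\a^t\in L^1_\loc$, we have
\begin{equation}\label{e.pointwise}
|\nabla u|^2\le|\s^{-1}|\,|\nabla u|_\s^2,\qquad |\a\nabla u|^2\le|\b|\,|\nabla u|_\s^2 .
\end{equation}
We define $H^1_\s(U)$ and $H^1_{\s,0}(U)$ as the closures of $C^\infty(\overline U)$ and $C_c^\infty(U)$ in the norm $\|u\|_{L^1(U)}+\|\nabla u\|_{\s,U}$. Here $C^\infty(\overline U)$ consists of restrictions of functions in $C_c^\infty(\R^d)$. Equations are understood in distributions, and $\A(U):=\{u\in H^1_\s(U):Lu=0\}$.

For a cube $Q$, let $\Gamma(Q)$ be the best constant in
\begin{equation}\label{e.Gamma}
\biggl|\fint_QW(u)\biggr|^2\le\Gamma(Q)\fint_Q|\nabla u|_\s^2,\qquad u\in\A(Q).
\end{equation}
In the notation of~\cite{AK,Lau}, it lies between the maximum and the sum of $|\s_*^{-1}(Q)|$ and $|\b(Q)|$. For integers $k\le0$, let $\mathcal Q_k$ be the partition of $\cu_0$ into cubes of side $3^k$. The conditions on the law $\P$ are the following.
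\begin{enumerate}
\item[(P1)] $\P\circ T_z=\P$ for all $z\in\Z^d$.
\item[(P2)] Events invariant under all $T_z$, $z\in\Z^d$, have probability $0$ or $1$.
\item[(P3)] $\langle|\s^{-1}|\rangle+\langle|\b|\rangle<\infty$.
\item[(P4$'$)] For some $\gamma\in(0,1)$, almost surely $\displaystyle\limsup_{R\to\infty}\,\sup_{k\le0}\,\max_{Q\in\mathcal Q_k}3^{2\gamma k}\,\Gamma(RQ)<\infty$.
\end{enumerate}
Condition (P4) of~\cite{Lau}, in which the scale is likewise a real parameter, implies (P4$'$) with $\gamma=\max\{s,t\}$. The next two examples are checked in Appendix~\ref{s.examples}.

\begin{example}\label{ex.stiff}
Let $\lambda_z\in[1,\infty)$, $z\in\Z^d$, and let $\a=\lambda_zI$ on $z+\cu_{-1}$ and $\a=I$ elsewhere. This classical model of stiff inclusions is always elliptic on average. If the $\lambda_z$ are i.i.d.\ with $\E\log\lambda_0=\infty$, then (P3) and (P4$'$) both fail.
\end{example}

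\begin{example}\label{ex.fibres}
For $d\ge3$ and $\alpha\in(0,1)$ there is a scalar field satisfying (P1)--(P3) such that, for $\f=0$ and $g=x_1$, almost surely $\|\a^\ep\nabla u^\ep\|_{H^{-\alpha}(\cu_0)}\to\infty$.
\end{example}

\section{Solutions and coarse-graining}\label{s.det}

\subsection{Well-posedness and the chain rule}
Fix $\a\in\Omega$ and a bounded Lipschitz domain $U$. If $\s^{-1/2}F\in L^2(U)$, Galerkin approximation by smooth functions gives $w\in H^1_{\s,0}(U)$ with
\begin{equation}\label{e.galerkin}
\int_U\nabla\varphi\cdot(\a\nabla w+F)=0\quad\text{for all }\varphi\in C_c^\infty(U),\qquad\|\nabla w\|_{\s,U}^2\le-\int_UF\cdot\nabla w .
\end{equation}
The same holds for the Neumann problem, with $w\in H^1_\s(U)$ and $\varphi\in C^\infty(\overline U)$. For bounded $\f$ and Lipschitz $g$, the choice $F=\f+\a\nabla g$ gives a solution $u=g+w$ of the Dirichlet problem for $-Lu=\nabla\cdot\f$. Expanding the square, we find
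\begin{equation}\label{e.energy}
\|\nabla u\|_{\s,U}^2\le\int_U\bigl(\nabla g\cdot\a\nabla u-\f\cdot(\nabla u-\nabla g)\bigr).
\end{equation}
We take $g$ to be bounded and Lipschitz on $\R^d$, and extend $u$ by $g$ outside $U$.

For open $V$, let $H^1_{\s,\loc}(V)$ consist of the functions lying in $H^1_\s(B)$ for all balls $B\Subset V$, and let
\[
D(V):=\{u\in H^1_{\s,\loc}(V):Lu\in L^1_\loc(V)\}.
\]
The following lemma extends the truncation argument used for uniqueness in~\cite{Feh,Lau}. Repeated indices are summed.

\begin{lemma}\label{l.chain}
Let $G\in C^2(\R^N)$ have bounded first and second derivatives.
\begin{enumerate}
\item[\textup{(1)}] If $u=(u_1,\dots,u_N)\in D(V)^N$, then $G(u)\in D(V)$ and
\begin{equation}\label{e.chain}
LG(u)=\partial_iG(u)\,Lu_i+\partial_{il}G(u)\,\nabla u_i\cdot\s\nabla u_l .
\end{equation}
\item[\textup{(2)}] Let $N=1$, and let $u$ be a limit in $H^1_{\s,\loc}(\R^d)$ of Lipschitz functions $u^j$ with $G'(u^j)=0$ on $V\setminus U$. If $(Lu)|_U\in L^1(U)$, then $G(u)\in D(V)$, and~\eqref{e.chain} holds in $V$ with its right side multiplied by $\indc_U$.
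\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi\in C_c^\infty(V)$ be supported in a ball $B\Subset V$. Take Lipschitz $u^j\to u$ in $H^1_\s(B)$ and almost everywhere. Then $G(u^j)\to G(u)$ in $H^1_\s(B)$. Test the equation for $u_i$ with $\varphi_i^j:=\varphi\,\partial_iG(u^j)$ and sum over $i$. This is allowed because the fluxes are integrable and $\varphi^j_i$ is Lipschitz; in case (2), $\varphi_i^j$ vanishes outside $U$. The terms containing $Lu_i$ or $\s$ converge to the expected limits, so it remains to show that
\[
\int\nabla\varphi_i^j\cdot\k\nabla u_i\to\int\nabla\varphi\cdot\k\nabla G(u).
\]
Under the first alternative in~\eqref{e.skew} we may pass to the limit directly, and $\partial_{il}G(u)\nabla u_l\cdot\k\nabla u_i=0$ by skew-symmetry. Under the second, density gives $\int\nabla\phi\cdot\k\nabla w=-\int\phi\,(\nabla\cdot\k)\cdot\nabla w$ for $w\in H^1_\s(B)$ and Lipschitz $\phi$ compactly supported in $B$. Dominated convergence then gives
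\[
\int\nabla\varphi_i^j\cdot\k\nabla u_i=-\int\varphi_i^j(\nabla\cdot\k)\cdot\nabla u_i\to-\int\varphi\,(\nabla\cdot\k)\cdot\nabla G(u)=\int\nabla\varphi\cdot\k\nabla G(u).\qedhere
\]
\end{proof}

We record two consequences. First, $\int Lw=0$ if $w\in D(V)$ has compact support. Hence, for bounded $w,\zeta\in D(V)$ with $\zeta$ compactly supported,
\begin{equation}\label{e.green}
0=\int L(\zeta w)=\int\bigl(\zeta Lw+wL\zeta+2\nabla\zeta\cdot\s\nabla w\bigr).
\end{equation}
Second, we have a maximum principle. Suppose that $0\le Lu\in L^1(U)$ in $U$, and that $u$ is a limit in $H^1_{\s,\loc}(\R^d)$ of Lipschitz functions which are at most $c$ outside $U$. Then $u\le c$. Indeed, apply (2) with $V=\R^d$, $G=0$ on $(-\infty,c]$ and $G''>0$ on $(c,\infty)$, to get $\int_UG''(u)|\nabla u|_\s^2\le\int LG(u)=0$. In particular the Dirichlet problem has a unique solution.

\subsection{Coarse-grained energy estimates}
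The next estimate is needed only for Corollary~\ref{c.coarse}. It is a version of~\cite[Propositions 2.3 and 2.4]{Lau}, and we include a short proof.

\begin{proposition}\label{p.besov}
Suppose that $\Gamma(Q)\le N^23^{-2\gamma k}$ for all $k\le0$ and $Q\in\mathcal Q_k$, and let $\beta\in(\gamma,1)$. There is $C(N,\beta,\gamma,d)$ such that, if $\psi$ and $\f$ are smooth on $\overline{\cu}_0$ and $u\in H^1_\s(\cu_0)$ solves $-Lu=\nabla\cdot\f$, then
\begin{equation}\label{e.besov}
\biggl|\int_{\cu_0}\psi\,W(u)\biggr|\le C\|\psi\|_{H^\beta}\bigl(\|\nabla u\|_{\s,\cu_0}+\|\f\|_{H^\beta}\bigr).
\end{equation}
If $u$ has smooth boundary values $g$, then $\|\nabla u\|_{\s,\cu_0}+\|W(u)\|_{H^{-\beta}}\le C(\|\f\|_{H^\beta}+\|\nabla g\|_{H^\beta})$.
\end{proposition}

\begin{proof}
Let $E_k$ denote averaging over the cubes of $\mathcal Q_k$. Set $\f_0=E_0\f$ and $\f_k=E_k\f-E_{k+1}\f$ for $k<0$, and define $\psi_k$ likewise. The fractional Poincar\'e inequality gives $\|\f_k\|_{L^2}\le C3^{\beta k}\|\f\|_{H^\beta}$.

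Fix $j\le0$. For $k<j$, let $\rho_k$ solve~\eqref{e.galerkin} with $F=\f_k$ separately in each cube of $\mathcal Q_j$, with either Dirichlet conditions throughout or Neumann conditions throughout. Then $\rho_k\in\A(Q)$ for each $Q\in\mathcal Q_k$, so~\eqref{e.Gamma} gives
\[
\|\nabla\rho_k\|_{\s,\cu_0}^2\le-\int\f_k\cdot E_k\nabla\rho_k\le N3^{-\gamma k}\|\f_k\|_{L^2}\|\nabla\rho_k\|_{\s,\cu_0},
\]
with gradients taken cube by cube. Thus $\rho=\sum_{k<j}\rho_k$ satisfies $\|\nabla\rho\|_{\s,\cu_0}\le C\|\f\|_{H^\beta}$ and solves the same problems with $F=\f-E_j\f$. In particular $u-\rho\in\A(Q)$ for $Q\in\mathcal Q_j$. The Dirichlet choice has $E_j\nabla\rho=0$, and the Neumann choice has $E_j(\a\nabla\rho)=0$. Applying~\eqref{e.Gamma} to $u-\rho$ in both cases, we get
\[
\|E_jW(u)\|_{L^2}\le C3^{-\gamma j}\bigl(\|\nabla u\|_{\s,\cu_0}+\|\f\|_{H^\beta}\bigr).
\]
Since $\int\psi W(u)=\sum_j\int\psi_jE_jW(u)$, this proves~\eqref{e.besov}. The last claim follows by inserting~\eqref{e.besov} in~\eqref{e.energy}.
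\end{proof}

As in~\cite{Lau}, this estimate defines the solution for $\f\in H^\beta$ and $g\in H^{1+\beta}$ by density.

\section{Convergence of the coarse-grained averages}\label{s.conv}

In this section we assume (P1), (P2) and statement (i) of Theorem~\ref{t.main}. When they are applied to functions carrying a superscript $\ep$, the symbols $L$, $W$, $|\cdot|_\s$ and the function spaces refer to $\a^\ep$.

\subsection{Ergodic theorem}
A random field $F$ is \emph{stationary} if $F(T_z\a,x)=F(\a,x+z)$ for $z\in\Z^d$. If also $\langle|F|\rangle<\infty$, the ergodic theorem~\cite[Chapter 7]{JKO} states that, almost surely, $F(\cdot/\ep)\to\langle F\rangle$ weakly in $L^1$ of every bounded set $U$. By uniform integrability it follows that, along any sequence $\ep\to0$,
\begin{equation}\label{e.ergodic}
\int_Uw^\ep F(\cdot/\ep)\to\langle F\rangle\int_Uw\quad\text{if the $w^\ep$ are uniformly bounded and $w^\ep\to w$ in measure.}
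\end{equation}
We also use the identity $\langle\sum_zF_0(T_z\a,\cdot-z)\rangle=\E\int_{\R^d}F_0$, for nonnegative or integrable $F_0$.

Measurability causes no difficulty below. Dirichlet solutions are weak limits of their Galerkin approximations. For a ball or cube $U$, the closed subspace $\s^{1/2}\nabla\A(U)$ of $L^2(U)$ is the intersection of the closed span of countably many measurable vectors with the orthogonal complement of another such span. Hence the projection onto it is measurable.

We write $[\psi]_R:=\max_{0\le j\le m}R^j\|\nabla^j\psi\|_{L^\infty}$, with $m$ as in the next proposition, and $K:=20\sqrt d$.

\begin{proposition}\label{p.radius}
There are deterministic $m\in\N$ and $C<\infty$, and a stationary field $r\ge2d$, such that almost surely $r$ is $\frac1{4K}$-Lipschitz, $r(x)=o(|x|)$ at infinity, and the following hold for all $x\in\R^d$ and $R\ge r(x)$. For $\psi\in C_c^\infty(B_R(x))$ and $u\in\A(B_{KR}(x))$,
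\begin{equation}\label{e.hom}
\biggl|\int\psi\,W(u)\biggr|\le CR^{d/2}[\psi]_R\|\nabla u\|_{\s,B_{KR}(x)} .
\end{equation}
For $\f\in C_c^\infty(\R^d;\R^d)$ there is a solution $\rho\in H^1_\s(B_{KR}(x))$ of $-L\rho=\nabla\cdot\f$ such that, for all such $\psi$,
\begin{equation}\label{e.particular}
\|\nabla\rho\|_{\s,B_{KR}(x)}\le CR^{d/2+1}[\nabla\f]_R,\qquad\biggl|\int\psi\,W(\rho)\biggr|\le CR^{d+1}[\psi]_R[\nabla\f]_R .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: Uniform boundedness.}
Let $\rho_\f$ denote the solution of $-L\rho_\f=\nabla\cdot\f$ in $\cu_n$ with zero boundary values. Let $\Omega_m$ be the event that, for all integers $n\ge0$, all smooth $\psi,\f$ supported in $\overline{\cu}_{n-1}$ and all $u\in\A(\cu_n)$, we have, with $R=3^n$,
\begin{gather*}
\biggl|\int\psi W(u)\biggr|\le mR^{d/2}[\psi]_R\|\nabla u\|_{\s,\cu_n},\\
\|\nabla\rho_\f\|_{\s,\cu_n}\le mR^{d/2}[\f]_R,\qquad\biggl|\int\psi W(\rho_\f)\biggr|\le mR^d[\psi]_R[\f]_R .
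\end{gather*}
Suppose that $\a$ is elliptic on average, and rescale each $\cu_n$ to $\cu_0$. By~\eqref{e.average} with $\f=0$, the functionals $\psi\mapsto\int\psi W(u)$, with $u$ of energy at most one, are pointwise bounded. By~\eqref{e.average} and~\eqref{e.energy}, so are the seminorms $\f\mapsto\|\nabla\rho_\f\|_\s$, and hence also the bilinear maps $(\psi,\f)\mapsto\int\psi W(\rho_\f)$. All these maps are continuous on the Fr\'echet spaces of smooth functions supported in $\overline\cu_{-1}$. The Banach--Steinhaus theorem, in its linear and bilinear forms, makes the three families equicontinuous. This means that $\a\in\Omega_m$ for some $m$. We may therefore fix $m$ with $\P[\Omega_m]>0$.

\emph{Step 2: The radius.}
Let $\mathcal G:=\{z\in\Z^d:T_z\a\in\Omega_m\}$. By the ergodic theorem every ball meets $\ep\mathcal G$ for all small $\ep$, so $\dist(y,\mathcal G)=o(|y|)$. Thus
\[
r(x):=2d+\sup_{y\in\R^d}\Bigl(\dist(y,\mathcal G)-\frac{|x-y|}{4K}\Bigr)
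\]
is finite, stationary, $\frac1{4K}$-Lipschitz and sublinear. If $R\ge r(x)$, there is $z\in\mathcal G$ with $|z-x|\le R$. For the least $n$ with $3^{n-1}\ge4R$ we have $B_R(x)\subset z+\cu_{n-1}$ and $z+\cu_n\subset B_{KR}(x)$, which gives~\eqref{e.hom}. For~\eqref{e.particular}, take instead the least $n$ with $B_{2KR}(x)\subset z+\cu_{n-1}$. Solve the zero Dirichlet problem in $z+\cu_n$ with datum $\chi\,(\f-\f(x))$, where $\chi$ is a standard cutoff between $B_{KR}(x)$ and $B_{2KR}(x)$.
\end{proof}

The estimates are scale invariant. They therefore hold for $\a^\ep$ when $R\ge\ep r(x/\ep)$, and this threshold tends to zero locally uniformly. Subtracting $\rho$, we see that any solution of~\eqref{e.pde} in $B_{KR}(x)$ satisfies
\begin{equation}\label{e.local}
\biggl|\int\psi\,W(u^\ep)\biggr|\le CR^{d/2}[\psi]_R\bigl(\|\nabla u^\ep\|_{\s,B_{KR}(x)}+R^{d/2+1}[\nabla\f]_R\bigr).
\end{equation}
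Now let $U$ be bounded and open and $\psi\in C_c^\infty(U)$. Split $\psi$ with a partition of unity at a small scale $\delta$, and apply~\eqref{e.local} with $R=\delta$ and the Cauchy--Schwarz inequality. For all small $\ep$, every solution in $U$ then satisfies
\begin{equation}\label{e.global}
\biggl|\int\psi\,W(u^\ep)\biggr|\le C\bigl(\|\psi\|_{L^2}+C_\psi\delta\bigr)\bigl(\|\nabla u^\ep\|_{\s,U}+\delta|U|^{1/2}\|\f\|_{C^{m+1}}\bigr).
\end{equation}

Fix an even mollifier $\eta\in C_c^\infty(B_{1/2})$ and write $\eta_R=R^{-d}\eta(\cdot/R)$.

\begin{proposition}\label{p.compact}
Almost surely the following holds. Let $U$ be a bounded domain, let $\ep\to0$ along a sequence, and let $u^\ep\in H^1_{\s,\loc}(U)$ solve~\eqref{e.pde}. The smooth datum $\f$ may depend on $\ep$, provided that it is bounded in $C^{m+1}(\R^d)$. Suppose that $M:=\limsup\|\nabla u^\ep\|_{\s,U}<\infty$. Then, along a subsequence and for suitable constants $c^\ep$,
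\[
u^\ep-c^\ep\to u\ \text{ in }\mathcal D'(U)\text{ and in measure},\qquad\a^\ep\nabla u^\ep\to\g\ \text{ in }\mathcal D'(U),
\]
and $\|\nabla u\|_{L^2(U)}+\|\g\|_{L^2(U)}\le CM$, with $C$ depending only on $\P$ and $d$.
\end{proposition}

\begin{proof}
By~\eqref{e.global}, $W(u^\ep)$ is bounded in $\mathcal D'(U)$. Sending $\delta\to0$ shows that its limit points have $L^2$ norm at most $CM$. Since $U$ is connected, every test function of mean zero is the divergence of a test field. Thus only the convergence in measure remains to be proved.

Fix $V\Subset U$ and a small $\delta>0$. Write $\eta-\eta_2$ as the divergence of a field in $C_c^\infty(B_1)$. Then~\eqref{e.local} gives, for $x\in V$ and $\ep r(x/\ep)\le R\le\delta$,
\begin{equation}\label{e.telescope}
|u^\ep*\eta_R-u^\ep*\eta_{2R}|(x)\le C'R\bigl(1+R^{-d/2}\|\nabla u^\ep\|_{\s,B_{KR}(x)}\bigr).
\end{equation}
Here and below $C'$ is independent of $\ep$, $R$ and $\delta$. By Fubini's theorem, the right side has $L^1(V)$ norm at most $C'R$.

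Given $N\ge 2d$ and $N'$, let $V^\ep$ be the part of $V$ covered by the cells $\ep(z+\cu_0)$ for which $r\le N$ on $z+\cu_0$ and $\int_{B_{2N}(z)}|\s^{-1}|\le N'$. Choose $R_0=2^{-j}\delta\in[N\ep,2N\ep)$. On each of these cells, the $L^1$ Poincar\'e inequality and~\eqref{e.pointwise} bound the integral of $|u^\ep-u^\ep*\eta_{R_0}|$ by $C(N,N')\ep^{1+d/2}\|\nabla u^\ep\|_{\s,B_{2N\ep}(\ep z)}$. The sum of these bounds is $O(\ep)$. Adding~\eqref{e.telescope} over $R=R_0,2R_0,\dots,\delta/2$, we get
\[
\limsup_{\ep\to0}\|u^\ep-u^\ep*\eta_\delta\|_{L^1(V^\ep)}\le C'\delta .
\]
By the ergodic theorem, $\limsup|V\setminus V^\ep|$ is as small as we wish if $N$ and then $N'$ are large. Also $(u^\ep-c^\ep)*\eta_\delta\to u*\eta_\delta$ pointwise on $V$. Sending $\delta\to0$ completes the proof.
\end{proof}

Let $\mathcal H$ be the Hilbert space of stationary vector fields with inner product $\langle\xi\cdot\s\xi'\rangle$. Let $\mathcal S$ be the closed subspace of fields whose restriction to each $\cu_n$ almost surely lies in $\nabla\A(\cu_n)$. The next proposition represents the averages of an arbitrary solution by elements of $\mathcal S$. It takes the place of the subadditive ergodic theorem used in~\cite{Lau}.

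\begin{proposition}\label{p.represent}
There is a linear map $P\mapsto y_P$ from $\R^{2d}$ to $\mathcal S$ such that almost surely the following holds. If $U$ is bounded and open, $\ep\to0$, and $u^\ep\in H^1_{\s,\loc}(U)$ have bounded energy and satisfy $Lu^\ep=0$, then
\begin{equation}\label{e.represent}
P\cdot W(u^\ep)-y_P(\cdot/\ep)\cdot\s^\ep\nabla u^\ep\to0\quad\text{in }\mathcal D'(U).
\end{equation}
\end{proposition}

\begin{proof}
It suffices to treat a basis vector $P$. We work in unscaled variables. Thus $Lu=0$ in $U/\ep$, the energy of $u$ is $O(\ep^{-d})$, and the test function is $\psi_\ep=\psi(\ep\,\cdot)$ with $\psi\in C_c^\infty(U)$.

\emph{Step 1: A representative in $\mathcal H$.}
For $z\in\Z^d$ put $r_z=r(z)$ and $V_z=B_{Kr_z}(z)$. Then $|r-r_z|\le r_z/4$ on $V_z$. Take $0\le\theta\in C_c^\infty(B_1)$ equal to one on $B_{1/2}$, and set $\theta_z=r_z^{-d}\theta((\cdot-z)/r_z)$. Counting lattice points shows that $\sum_z\theta_z\ge c>0$, and that the partition of unity $\varphi_z=\theta_z/\sum_{z'}\theta_{z'}$ satisfies
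\begin{equation}\label{e.overlap}
[\varphi_z]_{r_z}\le Cr_z^{-d},\qquad\sum_zr_z^{-d}\indc_{V_z}\le C .
\end{equation}
By~\eqref{e.hom} and the Riesz theorem there is a unique $\xi_z\in\nabla\A(V_z)$, which we extend by zero, such that
\[
\int\varphi_zP\cdot W(h)=\int\xi_z\cdot\s\nabla h\quad\text{for all }h\in\A(V_z),\qquad\|\xi_z\|_{\s,V_z}\le Cr_z^{-d/2}.
\]
The field $\xi=\sum_z\xi_z$ is stationary, and $|\xi|_\s^2\le C\sum_zr_z^d|\xi_z|_\s^2$ by~\eqref{e.overlap}. Therefore $\langle|\xi|_\s^2\rangle\le C\,\E[r_0^d\|\xi_0\|_{\s,V_0}^2]\le C$, and $\xi\in\mathcal H$.

There are $O(\ep^{-d})$ points $z$ for which $V_z$ meets the support of $\psi_\ep$. For these, $\ep r_z\to0$ uniformly, so $V_z\Subset U/\ep$ for small $\ep$. Summing over them,
\[
\int\psi_\ep\bigl(P\cdot W(u)-\xi\cdot\s\nabla u\bigr)=\sum_z\int(\psi_\ep-\psi_\ep(z))\bigl(\varphi_zP\cdot W(u)-\xi_z\cdot\s\nabla u\bigr).
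\]
By~\eqref{e.hom}, each term is bounded by $C_\psi\,\ep r_z\,r_z^{-d/2}\|\nabla u\|_{\s,V_z}$. By the Cauchy--Schwarz inequality and~\eqref{e.overlap}, the sum is $o(\ep^{-d})$. So~\eqref{e.represent} holds with $\xi$ in place of $y_P$.

\emph{Step 2: Projection onto $\mathcal S$.}
Let $\mathcal N$ be the set of $\chi\in\mathcal H$ such that, almost surely, $\int\psi_\ep\,\chi\cdot\s\nabla u=o(\ep^{-d})$ for all $U$, $\psi$ and sequences $u$ as above. It is a closed subspace, by the Cauchy--Schwarz inequality and the ergodic theorem. We claim that $\mathcal S^\perp\subset\mathcal N$. The orthogonal projection $y_P$ of $\xi$ onto $\mathcal S$ then satisfies~\eqref{e.represent}.

Take $\xi'\in\mathcal N^\perp$ and $n\in\N$. Let $\chi_0$ be the component of $\xi'|_{\cu_n}$ orthogonal to $\nabla\A(\cu_n)$ in the $\s$-weighted inner product, extended by zero. Put $\chi_z=\chi_0(T_z\a,\cdot-z)$ and $\chi=\sum_z\chi_z\in\mathcal H$. Since $\int\chi_z\cdot\s\nabla u=0$, we may subtract $\psi_\ep(z)$ as before and obtain
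\[
\biggl|\int\psi_\ep\,\chi\cdot\s\nabla u\biggr|\le C_\psi\ep3^n\sum_z\|\chi_z\|_{\s,z+\cu_n}\|\nabla u\|_{\s,z+\cu_n}=O(\ep^{1-d}).
\]
The sum is over the cubes meeting the support of $\psi_\ep$, and the last bound uses the ergodic theorem. So $\chi\in\mathcal N$, and $0=\langle\chi\cdot\s\xi'\rangle=\E\|\chi_0\|_{\s,\cu_n}^2$. As $n$ is arbitrary, $\xi'\in\mathcal S$. Thus $\mathcal N^\perp\subset\mathcal S$, which proves the claim.
\end{proof}

Each $\xi\in\mathcal S$ is the gradient of an entire solution $v$, and $v^\ep:=\ep v(\cdot/\ep)$ has locally bounded energy. By~\eqref{e.represent} and the ergodic theorem, $\nabla v^\ep$ converges almost surely in $\mathcal D'(\R^d)$ to the constant vector $\pi(\xi)$ given by
\begin{equation}\label{e.slope}
q\cdot\pi(\xi)=\langle y_{(q,0)}\cdot\s\xi\rangle,\qquad q\in\R^d .
\end{equation}

\subsection{The homogenized matrix}
Smooth cutoff functions may have unbounded energy as $\ep\to0$, so we build cutoffs from solutions.

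\begin{lemma}\label{l.cutoff}
Almost surely, for all concentric balls $B\Subset B'$ there are $\zeta^\ep\in D(\R^d)$ with $\indc_B\le\zeta^\ep\le\indc_{B'}$ and
\[
\limsup_{\ep\to0}\bigl(\|\nabla\zeta^\ep\|_{\s,\R^d}+\|L\zeta^\ep\|_{L^1(\R^d)}\bigr)<\infty .
\]
\end{lemma}

\begin{proof}
Take $g\in C_c^\infty(B')$ equal to one near $\overline B$. Solve $Lh^\ep=0$ in $U=B'\setminus\overline B$ with boundary values $g$. Since $\nabla g$ is compactly supported in $U$, the estimates~\eqref{e.energy} and~\eqref{e.global} give, for small $\ep$,
\[
\|\nabla h^\ep\|_{\s,U}^2\le\int\nabla g\cdot\a^\ep\nabla h^\ep\le C_g\|\nabla h^\ep\|_{\s,U}.
\]
Let $G:\R\to[0,1]$ be smooth, with $G=0$ on $(-\infty,0]$ and $G=1$ on $[1,\infty)$. Set $\zeta^\ep=G(h^\ep)$. Lemma~\ref{l.chain}(2) gives $L\zeta^\ep=\indc_UG''(h^\ep)|\nabla h^\ep|_\s^2$.
\end{proof}

\begin{proposition}\label{p.ahom}
The map $\pi:\mathcal S\to\R^d$ is bijective. There is a deterministic matrix $\ahom$ with $\shom>0$ such that, almost surely, $\g=\ahom\nabla u$ in Proposition~\ref{p.compact} whenever $\f$ is independent of $\ep$.
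\end{proposition}

\begin{proof}
\emph{Step 1: Injectivity.}
Let $\xi=\nabla v\in\mathcal S$ have $\pi(\xi)=0$. By Proposition~\ref{p.compact}, after subtracting constants, $v^\ep\to0$ in measure on $B_2$ along a sequence. For $\delta\in(0,1)$ put $w^\ep=\delta^2(1-\cos(v^\ep/\delta))$. Then
\[
|w^\ep|\le2\delta^2,\qquad|\nabla w^\ep|_\s\le\delta|\nabla v^\ep|_\s,\qquad Lw^\ep=\cos(v^\ep/\delta)\,|\nabla v^\ep|_\s^2 .
\]
Let $\zeta^\ep$ be the cutoff for $B_1\Subset B_2$. By~\eqref{e.green}, $\limsup\int\zeta^\ep Lw^\ep\le C\delta$, with $C$ independent of $\delta$. By~\eqref{e.ergodic}, $\int_{B_2}(1-\cos(v^\ep/\delta))|\nabla v^\ep|_\s^2\to0$, so $\liminf\int\zeta^\ep Lw^\ep\ge|B_1|\langle|\xi|_\s^2\rangle$. Sending $\delta\to0$ gives $\xi=0$.

\emph{Step 2: The matrix.}
By Step 1 and~\eqref{e.slope}, the fields $y_{(q,0)}$ span $\mathcal S$. Let $\ahom$ be any matrix with
\begin{equation}\label{e.ahom}
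y_{(0,p)}=y_{(\ahom^tp,0)}\qquad\text{for all }p\in\R^d .
\end{equation}
If $\f=0$, then~\eqref{e.represent} gives $(\a^\ep-\ahom)\nabla u^\ep\to0$ in distributions. In general, apply this to $u^\ep-\rho^\ep$ in a ball $B_{K\delta}(x)\Subset U$, with $\rho^\ep$ from Proposition~\ref{p.radius}. Taking $\psi=\eta_\delta(\cdot-x)$ in~\eqref{e.particular}, we find $|(\g-\ahom\nabla u)*\eta_\delta|(x)\le C_\f\delta$. Hence $\g=\ahom\nabla u$.

\emph{Step 3: Positivity.}
Fix a unit vector $p$ and a nonzero $\chi\in C_c^\infty(B_1)$, and set $\phi_N=N^{-1}\chi\sin(Np\cdot x)$. Solve~\eqref{e.pde} in $B_1$ with $\f=-\nabla\phi_N$ and zero boundary values. By~\eqref{e.energy} the energy is at most $\int\nabla\phi_N\cdot\nabla u^\ep$, so by~\eqref{e.global} it is bounded as $\ep\to0$. Proposition~\ref{p.compact} and Step 2 give a limit $u_N\in H^1(B_1)$ of mean zero with
\[
\nabla\cdot\shom\nabla u_N=\Delta\phi_N,\qquad\|\nabla u_N\|_{L^2}^2\le CI_N,\qquad I_N:=\int\nabla\phi_N\cdot\nabla u_N ,
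\]
where $C$ is independent of $N$. Thus $I_N\ge0$ and $u_N$ is bounded in $H^1(B_1)$, hence precompact in $L^2(B_1)$. In $\nabla\cdot\shom\nabla\phi_N-(p\cdot\shom p)\Delta\phi_N$ the terms of order $N$ cancel, and the rest tends weakly to zero in $L^2$. Therefore, as $N\to\infty$,
\[
(p\cdot\shom p)I_N=\int\nabla\phi_N\cdot\shom\nabla u_N+o(1)=\int|\nabla\phi_N|^2+o(1)\to\frac12\int\chi^2>0 .
\]
So $p\cdot\shom p>0$.

\emph{Step 4: Surjectivity.}
If $\pi$ is not onto, then $y_{(q,0)}=0$ for some $q\ne0$, by~\eqref{e.slope}. Then $\ahom-\lambda q\otimes q$ satisfies~\eqref{e.ahom} for every $\lambda$. This contradicts Step 3 for large $\lambda$.
\end{proof}

We define the harmonic coordinates $v=(v_1,\dots,v_d)$ by $\nabla v_i=\pi^{-1}(e_i)$. Their Gram matrix $\sigma_{ij}:=\langle\nabla v_i\cdot\s\nabla v_j\rangle$ is positive definite. By Proposition~\ref{p.compact}, almost surely and on any ball, $v^\ep(x)\to x$ in measure after subtracting constants.

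\section{Homogenization of the Dirichlet problem}\label{s.dir}

Ellipticity on average is an interior condition, so we must rule out boundary layers. The next lemma, which keeps the assumptions of Section~\ref{s.conv}, shows that limits cannot jump.

\begin{lemma}\label{l.jump}
Almost surely the following hold for every ball $V$, every sequence $\ep\to0$ and all uniformly bounded $w^\ep\in D(V)$.
\begin{enumerate}
\item[\textup{(1)}] If $Lw^\ep\ge0$, then
\begin{equation}\label{e.cacc}
\limsup_{\ep\to0}\bigl(\|\nabla w^\ep\|_{\s,B}+\|Lw^\ep\|_{L^1(B)}\bigr)<\infty\quad\text{for every ball }B\Subset V .
\end{equation}
\item[\textup{(2)}] If~\eqref{e.cacc} holds and $w^\ep\to w$ in measure, then $w\in H^1_\loc(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta^\ep$ be the cutoff for balls $B\Subset B'\Subset V$. For (1), add a constant so that $w^\ep\ge1$. Then $L(w^\ep)^2\ge2Lw^\ep+2|\nabla w^\ep|_\s^2$. Applying~\eqref{e.green} to $(\zeta^\ep)^2$ and $(w^\ep)^2$ gives
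\[
\int(\zeta^\ep)^2\bigl(Lw^\ep+|\nabla w^\ep|_\s^2\bigr)\le C+C\|\zeta^\ep\nabla w^\ep\|_{\s,V},
\]
and Young's inequality yields~\eqref{e.cacc}.

For (2), note that $\zeta^\ep w^\ep$ is supported in $\overline{B'}$ and also satisfies~\eqref{e.cacc}, by the chain rule. For $\phi\in C_c^\infty(B)$, apply~\eqref{e.green} to $\zeta^\ep w^\ep$ and $\phi(v^\ep)$. This gives
\[
\biggl|\int\zeta^\ep w^\ep\,\partial_{ij}\phi(v^\ep)\,\nabla v^\ep_i\cdot\s^\ep\nabla v^\ep_j\biggr|\le C\|\phi\|_{L^\infty}+C\|\nabla(\phi(v^\ep))\|_{\s,B'},
\]
with $C$ independent of $\phi$. We pass to the limit on both sides by~\eqref{e.ergodic}, and get
\[
\biggl|\int w\,\sigma_{ij}\partial_{ij}\phi\biggr|\le C\bigl(\|\phi\|_{L^\infty}+\|\nabla\phi\|_{L^2}\bigr).
\]
Take $\phi=\eta_\delta*(\chi^2w_\delta)$, where $w_\delta=\eta_\delta*w$ and $\chi\in C_c^\infty(B)$. Since $w$ is bounded and $\sigma>0$, we obtain $\|\chi\nabla w_\delta\|_{L^2}^2\le C+C\|\chi\nabla w_\delta\|_{L^2}$, uniformly in small $\delta$.
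\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Assume (i). Propositions~\ref{p.compact} and~\ref{p.ahom} give (a). For (b) we treat $\f=0$ and $g=0$ separately. It suffices to identify the limit along subsequences.

\emph{Step 1: The case $\f=0$.}
The $u^\ep$ are uniformly bounded by the maximum principle, and have locally bounded energy by Lemma~\ref{l.jump}(1). Exhausting $U$ by subdomains, we find a subsequence along which $u^\ep\to u$ in $L^1(U)$ and~\eqref{e.conv} holds. The limit is bounded and solves $\nabla\cdot\ahom\nabla u=0$.

Let $x_0\in\partial U$ and $c>g(x_0)$, and let $V$ be a ball about $x_0$ on which $g<c$. Let $G$ be smooth and convex, with bounded $G'$ and $G''$, vanishing exactly on $(-\infty,c]$. By Lemma~\ref{l.chain}(2), $G(u^\ep)\in D(V)$ and $LG(u^\ep)\ge0$. Lemma~\ref{l.jump} then gives $G(u)\indc_U\in H^1_\loc(V)$. So, near $x_0$, the function $G(u)$ is a bounded, nonnegative $H^1$ subsolution of a constant-coefficient equation, with zero trace on a Lipschitz boundary. It therefore tends to zero at $x_0$; see~\cite[Section 8.10]{GT}. Hence $\limsup_{x\to x_0}u(x)\le g(x_0)$. The same argument applies to $-u$, so $u$ attains the boundary values $g$ continuously. This identifies $u$.

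\emph{Step 2: The case $g=0$, assuming bounded energy.}
Along a subsequence, $u^\ep-c^\ep\to u\in H^1(U)$ as in Proposition~\ref{p.compact}. Let $G(t)=t^2/(1+t^2)$. By Lemma~\ref{l.chain}(2), $G(u^\ep)$ satisfies~\eqref{e.cacc} in every ball. If $|c^\ep|\to\infty$ along a subsequence, then $G(u^\ep)\to\indc_U$ in measure, contradicting Lemma~\ref{l.jump}(2). So we may take $c^\ep=0$. Then $G(u)\indc_U\in H^1(\R^d)$, which forces $u$ to have zero trace. Thus $u$ is the homogenized solution, $u^\ep\to u$ in measure and in distributions, and~\eqref{e.conv} holds.

\emph{Step 3: The energy bound and convergence in $L^1$.}
Take a ball $B\Supset U$ and $0\le\chi\in C_c^\infty(B)$ with $\chi\ge1+|\nabla\cdot\f|$ on $U$. On $\overline B$, the function $\chi$ is the divergence of a smooth field. Solve $-L\tau^\ep=\chi$ in $B$ with zero boundary values. The maximum principle gives $\tau^\ep\ge0$, and then, applied to $\pm u^\ep-\tau^\ep$ in $U$, it gives $|u^\ep|\le\tau^\ep$. By~\eqref{e.energy}, the energies of $u^\ep$ and $\tau^\ep$ are both at most $M^\ep:=\int\chi\tau^\ep$.

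Suppose that $M^\ep\to\infty$ along a sequence. Then the energy of $\tau^\ep/M^\ep$ tends to zero. By Proposition~\ref{p.compact}, a subsequence of $\tau^\ep/M^\ep$ converges in measure on $B$ to the constant $(\int\chi)^{-1}$. So $G(\tau^\ep/M^\ep)$ converges to a nonzero multiple of $\indc_B$, again contradicting Lemma~\ref{l.jump}(2).

Thus $M^\ep$ is bounded, and Step 2 applies to both $u^\ep$ and $\tau^\ep$. The nonnegative functions $\chi\tau^\ep$ converge in measure, and their integrals converge to the integral of the limit. They therefore converge in $L^1$. Since they dominate $|u^\ep|$, we get $u^\ep\to u$ in $L^1(U)$.

\emph{Step 4: Necessity.}
Assume (ii), and fix $\psi$ and $\f$ as in~\eqref{e.average}. By (b) and~\eqref{e.energy}, the zero Dirichlet solutions $\rho^\ep$ in $\cu_0$ have bounded energy, and $\int\psi W(\rho^\ep)$ is bounded. By (a), $\int\psi W(h^\ep)$ is bounded over all $\ep=3^{-n}$ and all $h^\ep\in\A(\cu_0)$ of energy at most one. Writing $u^\ep=\rho^\ep+(u^\ep-\rho^\ep)$ gives~\eqref{e.average} almost surely.
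\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.moments}]
By~\eqref{e.pointwise}, for measurable $A\subset U$,
\begin{equation}\label{e.ui}
\int_A|W(u^\ep)|\le\biggl(\int_A(|\s^{-1}|+|\b|)(\cdot/\ep)\biggr)^{1/2}\|\nabla u^\ep\|_{\s,U}.
\end{equation}
Together with the ergodic theorem, this gives (i). For bounded $\f$ and Lipschitz $g$, the estimate in~\eqref{e.galerkin} and the ergodic theorem give
\[
\limsup_{\ep\to0}\|\nabla u^\ep\|_{\s,U}\le C\bigl(\|\f\|_{L^2(U)}+\|\nabla g\|_{L^2(U)}\bigr).
\]
So $W(u^\ep)$ is uniformly integrable by~\eqref{e.ui}, and for smooth $\f$ the convergence~\eqref{e.conv} holds weakly in $L^1(U)$. The same two estimates, applied to differences, extend this to bounded $\f$ by approximation in $L^2$. Rellich's theorem gives $u^\ep\to u$ in $L^1(U)$.

Now take $U=\cu_0$, $\f=0$ and $g=p\cdot x$ on $U$. By~\eqref{e.energy}, $\limsup\|\nabla u^\ep\|_{\s,U}^2\le p\cdot\shom p$. The Cauchy--Schwarz inequality, applied to $\int q\cdot\nabla u^\ep$ and $\int q\cdot\a^\ep\nabla u^\ep$, gives in the limit
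\[
(q\cdot p)^2\le(q\cdot\langle\s^{-1}\rangle q)(p\cdot\shom p),\qquad(q\cdot\ahom p)^2\le(q\cdot\langle\b\rangle q)(p\cdot\shom p).
\]
Optimizing in $p$ yields $\shom^{-1}\le\langle\s^{-1}\rangle$ and $\ahom\shom^{-1}\ahom^t\le\langle\b\rangle$, which is~\eqref{e.bounds}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.coarse}]
Almost surely, Proposition~\ref{p.besov} applies to $\a^\ep$ for all small $\ep$, with $N$ independent of $\ep$. This gives (i). Take $\beta\in(\gamma,\alpha)$. For smooth data, $W(u^\ep)$ converges in distributions and is bounded in $H^{-\beta}(\cu_0)$, so it converges in $H^{-\alpha}(\cu_0)$ by compact embedding. The uniform bound in Proposition~\ref{p.besov} extends the conclusion to all data by density.
\end{proof}

For later use we note that, under (P3),
\begin{equation}\label{e.sigma}
\langle|\nabla v_i|\rangle<\infty,\qquad\langle\nabla v_i\rangle=e_i,\qquad\sigma=\shom .
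\end{equation}
The first two claims follow from~\eqref{e.pointwise} and the ergodic theorem, and likewise $\langle\a\nabla v_i\rangle=\ahom e_i$. For the third, test the identity $LG(p\cdot v^\ep)=G''(p\cdot v^\ep)|\nabla(p\cdot v^\ep)|_\s^2$ with $\varphi\in C_c^\infty(\R^d)$ and use~\eqref{e.ergodic}:
\[
(p\cdot\sigma p)\int\varphi\,G''(p\cdot x)=-\int G'(p\cdot x)\,\nabla\varphi\cdot\ahom p=(p\cdot\shom p)\int\varphi\,G''(p\cdot x).
\]

\section{Quenched invariance principles}\label{s.qip}

\subsection{Decomposition of the corrector}
The next lemma holds on any probability space with an ergodic, measure-preserving $\Z^d$-action.

\begin{lemma}\label{l.lipschitz}
Let $\phi$ be a random, locally Lipschitz function on $\R^d$ whose gradient is stationary, with $\langle|\nabla\phi|\rangle<\infty$ and $\langle\nabla\phi\rangle=0$. Then $\phi=\ell+\psi$, where $\psi$ is stationary, $\ell$ is Lipschitz with a deterministic constant, and almost surely $\ell(x)=o(|x|)$ at infinity.
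\end{lemma}

\begin{proof}
By the ergodic theorem, for a large deterministic $\lambda$ the stationary set
\[
\mathcal G:=\Bigl\{z\in\Z^d:\ \sup_{R\ge1}\fint_{B_R(z)}|\nabla\phi|\le\lambda\Bigr\}
\]
is almost surely nonempty. Write $\phi_R(z)=\fint_{B_R(z)}\phi$. For $z\in\mathcal G$ and $R\ge1$, the $L^1$ Poincar\'e inequality, summed over dyadic radii, gives $|\phi_1(z)-\phi_R(z)|\le C\lambda R$. If $z'\in\mathcal G$ and $R=|z-z'|\ge1$, it also gives $|\phi_R(z')-\phi_{2R}(z)|\le C\lambda R$. So $\phi_1$ is Lipschitz on $\mathcal G$, with a constant $\Lambda=C(d)\lambda$. Its extension
\[
\ell(x):=\inf_{z\in\mathcal G}\bigl(\phi_1(z)+\Lambda|x-z|\bigr)
\]
is finite and $\Lambda$-Lipschitz on $\R^d$. The difference
\[
\psi(x):=\phi(x)-\ell(x)=\sup_{z\in\mathcal G}\bigl(\phi(x)-\phi_1(z)-\Lambda|x-z|\bigr)
\]
depends only on increments of $\phi$ and commutes with lattice shifts. Hence it is stationary.

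It follows that $\nabla\ell$ is stationary and bounded. So $\ep\ell(x/\ep)\to p\cdot x$ uniformly on $\overline B_1$, where $p=\langle\nabla\ell\rangle$. On $B_1$, the function $\ep\phi(\cdot/\ep)$ minus its mean tends to zero in $L^1$, by the ergodic and Rellich theorems. Also $\ep\psi(\cdot/\ep)\to0$ in measure, by the ergodic theorem applied to $\indc_{\{|\psi|>N\}}$. Therefore $p=0$.
\end{proof}

No integrability of $\psi$ itself is claimed or needed. We will only use that it has finite energy.

In both models we have a process $M_t=X_t+\phi(X_t)$ which satisfies the quenched invariance principle, and each component of $\phi$ is as in Lemma~\ref{l.lipschitz}. For $\delta\in(0,\frac12)$ we have $|\ell(x)|\le\delta|x|+C_\delta$, and so
\[
\sup_{t\le T}|X_t-M_t|\le2C_\delta+2\delta\sup_{t\le T}|M_t|+2\sup_{t\le T}|\psi(X_t)| .
\]
It therefore suffices to prove, for each component of $\psi$ and almost every environment, that
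\begin{equation}\label{e.goal}
T^{-1/2}\sup_{t\le T}|\psi(X_t)|\to0\quad\text{in probability as }T\to\infty .
\end{equation}
This follows if, for each $N\in\N$, the quenched probability of the event
\begin{equation}\label{e.dyadic}
\sup_{t\le N4^k}|\psi(X_t)|\le2^{k+2}
\end{equation}
tends to one as $k\to\infty$. Indeed, for large $T$ and the least $k$ with $N4^k\ge T$, the right side of~\eqref{e.dyadic} is at most $8(T/N)^{1/2}$.

\subsection{The random conductance model}

\begin{proof}[Proof of Theorem~\ref{t.rcm}]
We use the following standard facts, valid under the hypotheses of the theorem; see~\cite{Bis,ADS} or~\cite[Section 3]{And}. The walk does not explode, and the environment seen from the walk is stationary and reversible under $\P$. There is a corrector $\phi:\Z^d\to\R^d$ with stationary increments, such that $X_t+\phi(X_t)$ satisfies the quenched invariance principle with a deterministic, nondegenerate covariance. Each component of $\phi$ is a limit of bounded stationary functions with respect to the energy
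\[
\mathcal E(f):=\E\sum_{|y|=1}\omega(0,y)\,|f(y)-f(0)|^2 .
\]

Since $\E[\omega(e)^{-1}]<\infty$, convergence in energy implies convergence of increments in $L^1(\P)$. So the increments of $\phi$ are integrable with mean zero, and Lemma~\ref{l.lipschitz} applies to the multilinear interpolation of each component. Since $\E[\omega(e)]<\infty$, the Lipschitz part $\ell$ has finite energy. Hence $\mathcal E(\psi)<\infty$.

For a bounded stationary $f$, under the annealed law $\mathbf P$,
\begin{equation}\label{e.LZ}
\mathbf E\Bigl[\sup_{t\le T}|f(X_t)-f(X_0)|^2\Bigr]\le CT\,\mathcal E(f).
\end{equation}
This is the forward--backward martingale estimate of Lyons and Zheng~\cite{LZ}. Indeed, if $L$ is the generator of the walk, then $Y_t=f(X_t)-f(X_0)-\int_0^tLf(X_r)\,dr$ is a martingale with $\mathbf EY_T^2=T\mathcal E(f)$. The same functional $\widehat Y$ of the environment process reversed at time $T$ has the same law. Outside the jump times, $2(f(X_t)-f(X_0))=Y_t-\widehat Y_T+\widehat Y_{T-t}$, and Doob's inequality gives~\eqref{e.LZ}.

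For $k\ge0$ let $f_k:=\min\{(|\psi|-2^k)_+,2^k\}$. Then $\sum_k|f_k(y)-f_k(0)|\le|\psi(y)-\psi(0)|$, so $\sum_k\mathcal E(f_k)\le\mathcal E(\psi)$. By~\eqref{e.LZ},
\[
\sum_{k\ge0}\mathbf P\Bigl[\sup_{t\le N4^k}|f_k(X_t)-f_k(X_0)|\ge2^k\Bigr]\le CN\mathcal E(\psi)<\infty .
\]
Also $f_k(X_0)=0$ for all large $k$. By the Borel--Cantelli lemma, $\mathbf P$-almost surely $\sup_{t\le N4^k}|\psi(X_t)|\le2^{k+1}$ for all large $k$. By Fubini's theorem the same holds almost surely under the quenched law, for almost every $\omega$. This gives~\eqref{e.dyadic}.
\end{proof}

\subsection{Diffusions}
Without reversibility, \eqref{e.LZ} is not available. We replace it with a Caccioppoli inequality which uses the equation satisfied by $\psi$.

\begin{proof}[Proof of Theorem~\ref{t.qip}]
The harmonic coordinates are smooth, by local elliptic regularity. By~\eqref{e.sigma}, Lemma~\ref{l.lipschitz} applies to $\phi=v_i-x_i$. Fix $i$ and write $v_i=x_i+\ell+\psi$. Put $F:=\a(e_i+\nabla\ell)$ and $\Theta:=|\nabla v_i|_\s^2+|\b|$. Then
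\begin{equation}\label{e.psi}
\nabla\cdot(\a\nabla\psi+F)=Lv_i=0,\qquad|\nabla\psi|_\s^2+F\cdot\s^{-1}F\le C\Theta,\qquad\langle\Theta\rangle<\infty .
\end{equation}

\emph{Step 1: Exit times.}
Fix $N\in\N$. Let $\tau_k$ be the exit time of $X$ from the open set $O_k=\{|\psi|<2^{k+2}\}$, or its explosion time if that comes first. Let $P_x$ and $E_x$ denote quenched probability and expectation, and set
\[
\mu_k:=(N4^k)^{-1},\qquad h_k(x):=E_x[e^{-\mu_k\tau_k}].
\]
The field $h=h_k$ is stationary with values in $[0,1]$. Exhausting $O_k$ by bounded smooth open sets shows that $h$ is smooth in $O_k$ and solves $Lh=\mu_kh$ there.

Take $Z\in C_c^\infty((-2,2);[0,1])$ equal to one on $[-1,1]$. Let $\theta,\theta',\theta''$ denote the function $Z(2^{-k}\cdot)^2$ and its derivatives, evaluated at $\psi$. With $A_k:=\{2^k<|\psi|<2^{k+1}\}$, we have
\[
|\theta'|\le C2^{-k}\theta^{1/2}\indc_{A_k},\qquad|\theta''|\le C4^{-k}\indc_{A_k}.
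\]
Let $\chi\in C_c^\infty(\R^d)$. Test the equation for $h$ with $h\theta\chi^2$, test~\eqref{e.psi} with $\frac12h^2\theta'\chi^2$, and add. Both test functions are Lipschitz with compact support in $O_k$. Since $\nabla\psi\cdot\a\nabla h+\nabla h\cdot\a\nabla\psi=2\nabla h\cdot\s\nabla\psi$, the result is
\begin{align*}
\int\theta\chi^2\bigl(\mu_kh^2+|\nabla h|_\s^2\bigr)
={}&-\int h\theta'\chi^2\,\nabla h\cdot(2\s\nabla\psi+F)-\frac12\int h^2\theta''\chi^2\,\nabla\psi\cdot(\s\nabla\psi+F)\\
&-\int h\chi\nabla\chi\cdot\bigl(2\theta\,\a\nabla h+h\theta'\,\a\nabla v_i\bigr).
\end{align*}
By~\eqref{e.pointwise}, \eqref{e.psi} and Young's inequality we may absorb the terms containing $\nabla h$. This leaves
\[
\mu_k\int\theta\chi^2h^2\le C4^{-k}\int\chi^2\,\Theta\indc_{A_k}+C\int|\b|\,|\nabla\chi|^2 .
\]
Choose $\indc_{\cu_n}\le\chi\le\indc_{\cu_{n+1}}$ with $|\nabla\chi|\le C3^{-n}$. Take expectations, divide by $3^{nd}$ and send $n\to\infty$. Since the sets $A_k$ are disjoint, we obtain
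\[
\sum_{k\ge0}\bigl\langle h_k^2\,\indc_{\{|\psi|\le2^k\}}\bigr\rangle\le CN\sum_{k\ge0}\langle\Theta\indc_{A_k}\rangle\le CN\langle\Theta\rangle<\infty .
\]
As $\psi$ is locally bounded, almost surely $h_k\to0$ in $L^2_\loc(\R^d)$. Interior estimates for $Lh_k=\mu_kh_k$ make the convergence locally uniform. Hence, for every $x$,
\[
P_x[\tau_k\le N4^k]\le e\,h_k(x)\to0 .
\]
This proves non-explosion and~\eqref{e.dyadic}, and therefore~\eqref{e.goal}.

\emph{Step 2: The martingale.}
This step is standard. The process $M_t=v(X_t)$ is a continuous local martingale, with brackets $[M_i,M_j]_t=2\int_0^t(\nabla v_i\cdot\s\nabla v_j)(X_r)\,dr$. The diffusion has a strictly positive transition density $p_t(x,y)$. Its transpose is the minimal heat kernel of $\nabla\cdot\a^t\nabla$, so $\int p_t(x,y)\,dx\le1$. Consequently $\langle E_\cdot[H(X_t)]\rangle\le\langle H\rangle$ for every stationary field $0\le H\le1$. Applying this also to $1-H$ and using non-explosion gives equality.

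Thus $\P\otimes dx$ on $\Omega\times\cu_0$ is invariant for the Markov process $(T_{z_t}\a,X_t-z_t)$, where $z_t$ is the lattice point nearest to $X_t$. It is also ergodic. Indeed, positivity of $p_t$ forces an invariant set to be independent of the second coordinate up to null sets, and then (P2) applies. By Birkhoff's theorem and~\eqref{e.sigma},
\[
t^{-1}[M_i,M_j]_t\to2\shom_{ij}\qquad P_x\text{-almost surely},
\]
for almost every $(\a,x)$. Since $X_1$ has a density, this holds for almost every $\a$ and every $x$. The martingale central limit theorem~\cite[Theorem 7.1.4]{EK} shows that $\ep M_{t/\ep^2}$ converges in law to a Brownian motion with covariance $2\shom$. Together with~\eqref{e.goal}, this proves the theorem.
\end{proof}

\appendix
\section{Proof of the examples}\label{s.examples}

\begin{proof}[Proof of Example~\ref{ex.stiff}]
For $\ep=3^{-n}$, the cube $\cu_0$ is tiled by cells $Q=\ep(z+\cu_0)$ with inclusions $Q'=\ep(z+\cu_{-1})$. Extend $u^\ep-\fint_{Q'}u^\ep$ from $Q'$ to $w\in H^1_0(Q)$ with $\|\nabla w\|_{L^2(Q)}\le C\|\nabla u^\ep\|_{L^2(Q')}$. Testing~\eqref{e.pde} with $w$ gives
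\[
\lambda_z\|\nabla u^\ep\|_{L^2(Q')}\le C\bigl(\|\nabla u^\ep\|_{L^2(Q)}+\|\f\|_{L^2(Q)}\bigr).
\]
Squaring, summing over the cells and using $\s\ge I$ gives~\eqref{e.average}. In the i.i.d.\ case (P3) clearly fails. Moreover $\Gamma(z+\cu_{-1})\ge\lambda_z$, and by the Borel--Cantelli lemma $\lambda_{ne_1}>10^n$ for infinitely many $n$. So (P4$'$) fails.
\end{proof}

\begin{proof}[Proof of Example~\ref{ex.fibres}]
Fix $1<\kappa<\frac2{1+\alpha}$. Let $\a=\lambda(x_2,x_3)I$, where $\lambda$ takes i.i.d.\ values $\lambda_z$ on the unit squares centred at $z\in\Z^2$, and $\P[\lambda_z>t]=t^{-\kappa}$ for $t\ge1$. Then (P1)--(P3) hold, and $u^\ep=x_1$ has flux $\lambda(\cdot/\ep)e_1$. By the Borel--Cantelli lemma, almost surely for small $\ep$ there is $z$ with $|\ep z|\le\frac14$ and $\lambda_z\ge\ep^{-2/\kappa+o(1)}$. Test the flux with a bump function on the corresponding square of side $\ep$, multiplied by a fixed bump function in the other variables. This test function has $H^\alpha$ norm at most $C\ep^{1-\alpha}$, and the pairing is at least $c\ep^2\lambda_z$. So the $H^{-\alpha}$ norm of the flux is at least $\ep^{1+\alpha-2/\kappa+o(1)}$, which diverges.
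\end{proof}

\end{document}
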